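\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\wt}{\widetilde}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\poly}{poly}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}}

\title{Quasi-Polynomial Time Simulation of Power-Law\\ Quantum Spin Chains at Every Temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
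\maketitle

\begin{abstract}
Quantum spin chains with couplings $r^{-\alpha}$ are basic models in statistical mechanics and in trapped-ion quantum simulation. For $\alpha>2$, their thermal states and short-time dynamics can be simulated classically in quasi-polynomial time. For $\alpha<2$, the interaction across a cut grows polynomially with the length $n$, thermal phase transitions occur, and general-purpose guarantees have been limited to high temperatures and very short times. We remove this limitation. For every $\alpha>1$, and for every $\alpha\ge0$ under Kac normalization, we compute a matrix product approximation of $\e^{zH}$ with relative error $\epsilon$ in deterministic time $\exp(O(\Lambda\log^6(n\Lambda/\epsilon)))$, where $\Lambda=1+|z|$. Partition functions, Gibbs states and real-time evolution can therefore be simulated in quasi-polynomial time up to polylogarithmic inverse temperatures and times. The starting point is that power-law couplings form a positive semidefinite Hankel matrix, which the bucket sparsification of Kapralov, Musco and Sheth reduces to polylogarithmic rank. Our main structural result is that, for two-body Hamiltonians of bounded local strength, the \emph{rank} of the couplings across a cut controls the cost of simulation, however large their norm is. Some such structure is necessary: if the couplings are only bounded by $r^{-\alpha}$, with $\alpha<2$, then approximating the partition function is NP-hard at constant temperature.
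\end{abstract}

\tableofcontents
\newpage

\section{Introduction}

A long-range spin chain consists of $n$ quantum spins on a line, with a coupling of size $r^{-\alpha}$ between spins at distance $r$. Such chains are realized by trapped ions, where $\alpha$ can be tuned between roughly $0$ and $3$, and by atoms in optical cavities, where $\alpha=0$ \cite{MCD21,DDM23}. They are also of classical interest: Dyson \cite{Dys69} showed that for $1<\alpha<2$ the ferromagnetic Ising chain orders at positive temperature, which no short-range chain does.

For short-range chains, classical simulation is well understood. The operator $\e^{zH}$ describes a thermal state when $z=-\beta$ and the dynamics when $z=-it$. For constant $|z|$ it is close to a \emph{matrix product operator} (MPO) of polynomial bond dimension, which can be found efficiently \cite{Has06,Osb06,MSVC15,KAA21}. We ask how slowly the couplings may decay before this kind of description is lost.

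\subsection{Simulating Power-Law Chains.}

We study Hamiltonians of the form
\begin{equation}\label{eq:model}
H=\sum_{i}h_i+\sum_{i}h_{i,i+1}+\sum_{a=1}^{B}\sum_{i<j}f_a(j-i)\,A_{a,i}A'_{a,j}.
\end{equation}
The local dimension $d$ and the number $B$ are constants. The operators $h_i,h_{i,i+1},A_{a,i},A'_{a,j}$ act on the indicated sites, are Hermitian with norm at most $1$, and are otherwise arbitrary. Fields, disorder, either sign of the coupling and non-commuting terms are all allowed. Each $f_a$ is \emph{completely monotone}, meaning that
\begin{equation}\label{eq:cm}
f_a(r)=\int_{[0,1]}x^{r-1}\,d\mu_a(x)\qquad(r=1,2,\dots)
\end{equation}
for a finite positive measure $\mu_a$. Every power law has this form, as one sees by substituting $x=\e^{-y}$ in $r^{-\alpha}=\Gamma(\alpha)^{-1}\int_0^\infty y^{\alpha-1}\e^{-yr}dy$. The energy scale of one site is
\[
g=1+\sum_{a=1}^B\sum_{r=1}^{n-1}f_a(r).
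\]
It is $O(1)$ for $\alpha>1$. For $0\le\alpha\le1$ it is $O(1)$ under the usual \emph{Kac normalization}, which divides the couplings by $\sum_{r<n}r^{-\alpha}$.

Achutha, Kim, Kimura and Kuwahara \cite{AKKK25} gave a quasi-polynomial time algorithm at every constant temperature for $\alpha>2$. Kim et al.\ \cite{KKM25} then showed that polynomial bond dimension suffices in that range. Both arguments rely on a bound for the norm of the interaction between the two sides of a cut. For $1<\alpha<2$ this norm is of order $n^{2-\alpha}$. Kuwahara and Saito \cite{KS20} identified its divergence as the point at which a chain may lose its one-dimensional character. Below the threshold, quasi-polynomial algorithms are known at high temperature \cite{SSA25}. To our knowledge, the following question has remained open:
\begin{quote}
\emph{Can power-law quantum chains with $\alpha<2$ be simulated classically in quasi-polynomial time at every temperature, including at and below a phase transition?}
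\end{quote}

\subsection{Our Contributions.}

We answer this question affirmatively for every exponent. Below, $\|\cdot\|_p$ is the Schatten $p$-norm.

\begin{theorem}[Quasi-Polynomial Time Simulation]\label{thm:main}
Let $H$ be as in \eqref{eq:model}, let $z\in\C$ and $\epsilon\in(0,1)$, and put $\Lambda=1+|z|g$. A deterministic algorithm running in time $\exp(O(\Lambda\log^6(n\Lambda/\epsilon)))$ returns an MPO $M$ such that
\[
\|M-\e^{zH}\|_p\le\epsilon\|\e^{zH}\|_p\qquad\text{for all }p\in[1,\infty].
\]
\end{theorem}

With $z=-\beta$ and $p=1$, this gives the partition function to relative error $\epsilon$. With $z=-it$ and $p=\infty$, it gives the time evolution in operator norm. No gap, clustering or mixing assumption is made. The running time is quasi-polynomial whenever $|z|g\le\polylog(n)$, so the unnormalized Coulomb chain $\alpha=1$ is also covered.

Theorem \ref{thm:main} comes from a structural result that does not mention decay at all. A two-body Hamiltonian has \emph{strength} $g$ if the terms touching any one site have total size at most $g$. It has \emph{cut rank} $K$ if the matrix of couplings between $\{1,\dots,c\}$ and $\{c+1,\dots,n\}$ has rank at most $K$ for every $c$. Definition \ref{def:ham} makes this precise.

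\begin{theorem}[Low Cut Rank Gives Small Bond Dimension]\label{thm:rank}
Let $H$ be a two-body Hamiltonian with strength $g$ and cut rank $K$. Let $z\in\C$, $\epsilon\in(0,1)$ and $\Lambda=1+|z|g$. There is an MPO $M$ of bond dimension
\[
\chi=\exp\big(O(K\Lambda\log^4(n\Lambda/\epsilon))\big)
\]
with $\|M-\e^{zH}\|_p\le\epsilon\|\e^{zH}\|_p$ for all $p\in[1,\infty]$. It can be computed within a time bound of the same form.
\end{theorem}

The interaction across a cut may have norm $\Theta(gn)$ here. To apply Theorem \ref{thm:rank}, we note that by \eqref{eq:cm} the couplings across a cut form a submatrix of a positive semidefinite Hankel matrix. Kapralov, Musco and Sheth \cite{KMS25} show that such a matrix is close to a low-rank matrix that is again Hankel. This yields one nearby Hamiltonian of polylogarithmic rank across all cuts.

For $\alpha>2$, earlier results need only an upper bound on the size of each coupling. For $\alpha<2$, such a bound is not enough.

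\begin{theorem}[Hardness without Hankel Structure]\label{thm:hard}
For every $\alpha\in(1,2)$ there is a $\beta_0$ such that the following problem is NP-hard for every fixed $\beta\ge\beta_0$. Given a classical Ising Hamiltonian $H=\sum_{i<j}J_{ij}\sigma_i\sigma_j$ with $|J_{ij}|\le|i-j|^{-\alpha}$, approximate $\tr\e^{-\beta H}$ within a factor of $2$.
\end{theorem}

We do not know whether Theorem \ref{thm:main} can be improved to polynomial time. For $\alpha>2$, our bond dimension is larger than that of \cite{KKM25}.

\head{Consequences.} Section \ref{sec:apps} gives quasi-polynomial time algorithms for sampling measurements of Gibbs states and of time-evolved states. It also bounds the thermal mutual information across a cut by $\polylog(n)$ at every constant temperature. Finally, since $\log\chi$ is linear in $K$, we obtain time $\exp(n^{1-1/D}\polylog(n))$ for power-law systems on $D$-dimensional grids.

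\subsection{Related Work.}

\head{Hankel matrices and exponential sums.} Beckermann and Townsend \cite{BT17} proved that positive semidefinite Hankel matrices have rapidly decaying eigenvalues. The structure-preserving version in \cite{KMS25} sorts exponentials into logarithmically many buckets and replaces each bucket by a fixed set of nodes. Our Lemma \ref{lem:bucket} is a variant of that argument. Our Lemma \ref{lem:leverage} is the polynomial leverage score bound used there, which goes back to \cite{MMM23}. For $r^{-\alpha}$ itself, short exponential sums were known earlier \cite{BM10}, and they are the standard way to write $H$ as an MPO \cite{CDV08,PMCV10,AKKK25}. The new difficulty is to pass from $H$ to $\e^{zH}$.

\head{Tensor networks for thermal states.} Cluster expansions of $\e^{-\beta H}$ were used to build tensor networks in \cite{Has06,KGK14,MSVC15}. We borrow from \cite{MSVC15} the device of controlling all Schatten norms for a short step and then taking a power. Kim, Kuwahara and Saito \cite{KKS25} proved a thermal area law for chains with $\alpha>1$ under an assumption on the decay of correlations. Kim and Kuwahara \cite{KK24,KK26} study the entanglement of ground states under collective interactions.

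\head{Low-rank and mean-field models.} Decoupling an interaction through auxiliary fields is the Hubbard--Stratonovich method \cite{Hub59}. It gives sampling algorithms for classical Ising models of approximately low rank \cite{KLR22}. Expanding functions of imaginary time in polynomials is a known numerical technique \cite{BHF11}, and the separation of tree diagrams from loop corrections is familiar from mean-field theory. Our analysis turns these ideas into a worst-case error bound. For dense quantum Hamiltonians, \cite{BCGW22} approximates the free energy with an extensive additive error. Certain quantum ferromagnets admit polynomial time algorithms at all temperatures by quite different methods \cite{Bra15,BG17}.

\subsection{Paper Organization.}
We outline the proofs in Section \ref{sec:overview} and fix notation in Section \ref{sec:prelim}. The MPO of Theorem \ref{thm:rank} is constructed in Section \ref{sec:exist}, and Theorem \ref{thm:hard} is proved in Section \ref{sec:hard}. Section \ref{sec:alg} gives the algorithm and completes Theorems \ref{thm:main} and \ref{thm:rank}. Applications and open questions are in Sections \ref{sec:apps} and \ref{sec:conclusion}.

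\section{Technical Overview.}\label{sec:overview}

\subsection{Existence of a Good Matrix Product Approximation.}

Suppose that the interaction across a cut is $\sum_{k\le K}A_k\otimes B_k$, where each $A_k$ and $B_k$ is a sum of one-site operators.

\head{Why direct expansions fall short.} A Dyson expansion in this interaction must be carried to order about $n^{2-\alpha}$. The $A_k$ do not commute with each other or with the rest of $H$, so the number of distinct terms is exponential in that order. Product formulas do better. When $H$ splits into a few groups of commuting terms, the exponential of each group has quasi-polynomial bond dimension. However, the known error bounds call for $2^{\Theta(\sqrt{\log n})}$ factors at the best order \cite{CST21}, and bond dimensions multiply. This route gives only $\exp(n^{o(1)})$.

\head{Polynomial modes in time.} Divide a short step into $R=\poly(n/\epsilon)$ slices. A bond between sites $i$ and $j$ acts on both sites in the same slice, so its two ends are tied together by the $R\times R$ identity matrix. Write this matrix as $\Pi+\Delta$, where $\Pi$ projects onto polynomials of degree at most $L=O(\log(n/\epsilon))$. Each bond now carries an index $k\le K$ and a time mode, which is \emph{low} if it comes from $\Pi$ and \emph{high} if it comes from $\Delta$.

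The two sides of the cut only need to agree on how many bonds carry each label. There are $K(L+1)$ low labels, so these counts take quasi-polynomially many values even when polynomially many bonds cross the cut. It remains to show that few high bonds are needed.

\head{Bridges cancel.} Expand in connected clusters of terms. Suppose that deleting a high bond separates a small cluster, and that one side contains only ordinary terms. After summing over the times of those terms, that side is a polynomial of low degree in the time of the bond. The matrix $\Delta$ annihilates it. Thus a small cluster with high bonds contributes only if one of them lies on a cycle.

\head{Cycles are rare.} A cycle that crosses the cut must cross it twice. The total weight of such cycles is therefore controlled by the \emph{squared Frobenius norm} of the couplings across the cut, in place of their sum. A matrix of rank $K$ and spectral norm at most $g$ has squared Frobenius norm at most $Kg^2$. Hence $O(K+L)$ high bonds suffice. We impose this limit at every node of a binary tree over the sites, and control all the truncations together by Cauchy's formula.

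\subsection{Hardness without Hankel Structure.}

For $\alpha<2$, a block of spins with hierarchical ferromagnetic couplings has nearly full magnetization at low temperature, so it behaves as one large spin. Two blocks of length $\ell$ can be coupled with total strength $\ell^2n^{-\alpha}$. If the number of blocks is a small power of $n$, this is polynomially large, and we can encode an arbitrary \textsc{Max-Cut} instance.

\subsection{The Simulation Algorithm.}

We first replace the measure in \eqref{eq:cm} by a signed measure on fixed nodes. Buckets shrink geometrically towards $x=1$, and on each one the function $x\mapsto x^r$ is close to a polynomial of low degree, uniformly in $r$. The resulting Hamiltonian has cut rank $O(\log n\log(n\Lambda/\epsilon))$. We then compute the tensors of the MPO by multiplying polynomials whose variables are the bond labels. Clusters appear only in the analysis.

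\section{Preliminaries and Notation.}\label{sec:prelim}

\subsection{Notation}

We write $[n]=\{1,\dots,n\}$ and assume $n\ge2$. Logarithms are in base $2$, and $\|\cdot\|$ is the operator norm. Running times count arithmetic operations and comparisons. An MPO of bond dimension $\chi$ is an operator
\[
\sum_{m_1,\dots,m_{n-1}\in[\chi]}T_1[m_1]\otimes T_2[m_1,m_2]\otimes\cdots\otimes T_n[m_{n-1}],
\]
where each $T_i[\cdot]$ acts on site $i$. Bond dimensions multiply under products, and the trace of an MPO takes time $\poly(n,\chi)$ to compute.

\begin{definition}[Strength and cut rank]\label{def:ham}
A two-body Hamiltonian is
\[
H=\sum_ih_i+\sum_{i<j}\sum_{a,b\in[q]}J_{ia,jb}\,O_{i,a}O_{j,b}.
\]
Here $h_i$ and $O_{i,a}$ are Hermitian operators on site $i$, $\|O_{i,a}\|\le1$, and $J$ is a real symmetric matrix with $J_{ia,ib}=0$. Let $w_{ij}=\sum_{a,b}|J_{ia,jb}|$. We say that $H$ has strength $g>0$ if $\|h_i\|+\sum_jw_{ij}\le g$ for all $i$. It has cut rank $K\ge1$ if $(J_{ia,jb})_{i\le c<j}$ has rank at most $K$ for all $c$.
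\end{definition}

Implicit constants may depend on $d$, $q$ and $B$. We may assume $K\le qn$. A \emph{term} is one of the operators $h_i$ or $J_{ia,jb}O_{i,a}O_{j,b}$. For $Y\subseteq[n]$, we let $H_Y$ be the sum of the terms supported in $Y$, regarded as an operator on all $n$ sites.

\subsection{Relative approximation of exponentials}

We write $M\approx_\delta\e^{zH}$ if $\|M-\e^{zH}\|_p\le\delta\|\e^{zH}\|_p$ for all $p\in[1,\infty]$.

\begin{lemma}\label{lem:holder}
Let $H$ and $E$ be Hermitian, let $z\in\C$, and let $N\ge1$ be an integer.
\begin{enumerate}
\item[(a)] If $M\approx_\delta\e^{zH}$, then $M^N\approx_{(1+\delta)^N-1}\e^{NzH}$.
\item[(b)] $\e^{z(H+E)}\approx_{\exp(|z|\|E\|)-1}\e^{zH}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $s\in(0,1]$ we have $\|\e^{szH}\|_{p/s}=\|\e^{zH}\|_p^s$. For (a), expand $(\e^{zH}+(M-\e^{zH}))^N$ and apply H\"older's inequality with exponent $pN$ on each factor. For (b), the $k$-th term of the Dyson series is $z^k$ times an integral of $\e^{s_0zH}E\e^{s_1zH}\cdots E\e^{s_kzH}$ over the simplex $\sum_js_j=1$, which has volume $1/k!$. By H\"older's inequality the integrand has $p$-norm at most $\|E\|^k\|\e^{zH}\|_p$.
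\end{proof}

\subsection{Polynomial tools}

\begin{lemma}[Interpolation]\label{lem:interp}
Let $\phi$ be real on an interval $I$ of length at most $\rho/2$. Suppose that $\phi$ is analytic and bounded by $C$ on the disc of radius $\rho$ around each point of $I$. Then its polynomial interpolant at any $\ell$ distinct nodes of $I$ has error at most $C2^{-\ell}$ on $I$.
\end{lemma}
\begin{proof}
The error is at most $(\rho/2)^\ell\max_I|\phi^{(\ell)}|/\ell!$, and Cauchy's estimate gives $|\phi^{(\ell)}|/\ell!\le C\rho^{-\ell}$.
\end{proof}

\begin{lemma}[Leverage scores of polynomials]\label{lem:leverage}
Let $L\ge1$ and $R\ge8L^2$. Let $\Pi$ be the orthogonal projection of $\R^{[R]}$ onto polynomials of degree at most $L$, and let $\Delta=I-\Pi$. Then $\sum_{s'}|\Delta(s,s')|\le9L$ for every $s$.
\end{lemma}
\begin{proof}
Let $\phi$ have degree at most $L$, and let $m$ be the maximum of $|\phi|$ on the real interval $[1,R]$. Markov's inequality for polynomials states that $|\phi'|\le2L^2m/(R-1)$ on this interval. So $|\phi|\ge m/2$ on a subinterval of length $(R-1)/(4L^2)\ge1$, which contains at least $R/(16L^2)$ integers. Hence $\sum_s\phi(s)^2\ge m^2R/(64L^2)$, and
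\[
\Pi(s,s)=\max_{\phi\ne0}\frac{\phi(s)^2}{\sum_{s'}\phi(s')^2}\le\frac{64L^2}{R}.
\]
Row $s$ of $\Pi$ has Euclidean norm $\sqrt{\Pi(s,s)}$, so its $\ell_1$ norm is at most $8L$.
\end{proof}

\section{Existence of a Good Matrix Product Approximation.}\label{sec:exist}

Throughout this section, $H$ has strength $g$ and cut rank $K$. The main work is to approximate one short step.

\begin{proposition}\label{prop:step}
Let $\delta\in(0,1)$ and $L=\lceil\log(24n/\delta)\rceil$. If $\zeta\in\C$ satisfies $|\zeta|g\le1/(420L)$, then there is an MPO $M\approx_\delta\e^{\zeta H}$ of bond dimension $\exp(O(KL^3))$.
\end{proposition}

We fix the parameters
\[
R=\lceil24n^2/\delta\rceil+8L^2,\qquad \tau=\zeta/R,\qquad Q=2q^2K+L,
\]
and take $\Pi$ and $\Delta$ from Lemma \ref{lem:leverage}.

\subsection{Slices and Polynomial Modes}

For $Y\subseteq[n]$, define the \emph{slice operator}
\[
S_Y=\sum_F\prod_{h\in F}\tau h,
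\]
where $F$ ranges over all sets of terms of $H_Y$ with pairwise disjoint supports, including the empty set. Let $S=S_{[n]}$.

\begin{lemma}\label{lem:slice}
We have $S^R\approx_{\delta/2}\e^{\zeta H}$. Moreover, $\|S_{[n]\setminus X}^R\|_p\le2\e^{|X|}\|\e^{\zeta H}\|_p$ for all $X\subseteq[n]$ and all $p$.
\end{lemma}
\begin{proof}
The norms of the terms sum to at most $gn$, and $|\tau|gn\le n/R\le1$. The operators $S_Y$ and $\e^{\tau H_Y}$ agree to first order in $\tau$. In each, the part of order $k$ has norm at most $(n/R)^k/k!$. So their difference has norm at most $2n^2/R^2$. Since $\|\e^{-\tau H_Y}\|\le\e$, it follows that $S_Y\approx_{6n^2/R^2}\e^{\tau H_Y}$.

Lemma \ref{lem:holder}(a) and $6n^2/R\le\delta/4$ now give $S_Y^R\approx_{\delta/2}\e^{\zeta H_Y}$. For the second claim, combine this with Lemma \ref{lem:holder}(b) and $\|H-H_{[n]\setminus X}\|\le g|X|$.
\end{proof}

Halve $[n]$ recursively to obtain a binary tree of depth $\lceil\log n\rceil$. From now on, \emph{vertex} means one of its $n-1$ internal vertices. A vertex $v$ corresponds to an interval $I_v$ with left and right halves $I_v^-$ and $I_v^+$. Each pair $i<j$ \emph{belongs} to the unique vertex with $i\in I_v^-$ and $j\in I_v^+$. We give each vertex a complex parameter $\lambda_v$ and a kernel
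\[
\kappa_v=\Pi+\lambda_v\Delta=I+(\lambda_v-1)\Delta.
\]

\begin{definition}[Configurations]\label{def:config}
A \emph{slot} is a pair $(i,s)\in[n]\times[R]$. There are two kinds of \emph{events}.
\begin{itemize}
\item A site event places $h_i$ in a slot $(i,s)$. Its weight is $\tau$.
\item A bond event, for $i<j$, places $O_{i,a}$ in a slot $(i,s)$ and $O_{j,b}$ in a slot $(j,s')$. Its weight is $\tau J_{ia,jb}\,\kappa_v(s,s')$, where $v$ is the vertex to which the pair belongs.
\end{itemize}
A \emph{configuration} is a set of events that occupy disjoint slots. On each site, multiply the operators in its occupied slots in order of increasing $s$. The \emph{value} of the configuration is the tensor product of these operators, times the product of the weights. Let $U(\lambda)$ be the sum of the values of all configurations.
\end{definition}

The operator $U(\lambda)$ is a polynomial in $\lambda=(\lambda_v)_v$. When every $\lambda_v$ equals $1$, the two ends of each bond lie in the same slice, and so $U(1,\dots,1)=S^R$. Our approximation is
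\begin{equation}\label{eq:M}
M=\text{the sum of the coefficients of $U(\lambda)$ at monomials of degree at most $Q$ in each $\lambda_v$}.
\end{equation}
To show that $M$ is close to $S^R$, we bound how much $U$ can grow when some of the parameters move away from $1$.

\begin{lemma}[Growth bound]\label{lem:growth}
Let $\cA$ be a set of vertices. Suppose that $|\lambda_v|\le2$ for $v\in\cA$ and $\lambda_v=1$ for $v\notin\cA$. Then, for all $p$,
\[
\|U(\lambda)\|_p\le2\exp\big(1+q^2K|\cA|\big)\,\|\e^{\zeta H}\|_p.
\]
\end{lemma}

We prove this in the next two subsections, keeping $\cA$ and $\lambda$ fixed.

\subsection{Cancellation of Bridges}

Split the weight of each bond event according to $\kappa_v=I+(\lambda_v-1)\Delta$. A bond event is then either \emph{plain}, with $s=s'$ and weight $\tau J_{ia,jb}$, or \emph{marked}, with weight $\tau J_{ia,jb}(\lambda_v-1)\Delta(s,s')$. Marked events occur only for $v\in\cA$.

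The \emph{type} of an event records its term and whether it is marked, but not its slices. A \emph{diagram} $G$ is a finite multiset of types. We view it as a multigraph on the set $\supp G$ of sites that it touches, with bond types as edges and site types as loops. Its number of elements is $|G|$. Let $W(G)$ be the sum of the values of all configurations whose multiset of types is $G$.

\begin{lemma}[Bridges cancel]\label{lem:bridge}
Let $G$ be a connected diagram with $|G|\le L+1$ and at least one marked edge. If no marked edge lies on a cycle, then $W(G)=0$. Here two parallel edges count as a cycle.
\end{lemma}
\begin{proof}
Deleting the marked edges splits $\supp G$ into at least two connected pieces. The marked edges join these pieces in a tree. Let $Y$ be a leaf piece. It is attached to the rest of $G$ by a single marked edge, which places some operator $O_{i,a}$ at a site $i\in Y$. The piece contains $m\le L$ further elements, none of them marked.

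The two sides of this edge use disjoint sets of sites, and $\Delta$ is symmetric. Therefore $W(G)$ is a scalar multiple of
\[
\sum_{s,s'}\Delta(s,s')\,\Phi(s)\otimes\Phi'(s').
\]
Here $\Phi(s)$ sums over the placements of the $m$ elements in $Y$, given that slot $(i,s)$ holds $O_{i,a}$, and $\Phi'(s')$ is the corresponding sum for the other side.

Label the $m$ elements, which changes $\Phi$ only by a constant factor. Each of them has a single slice $s_1,\dots,s_m$ and a weight that does not depend on that slice. Group the placements by the relative order, with ties, of $s,s_1,\dots,s_m$. This order pattern determines whether the slots are disjoint, and it determines the resulting operator. A pattern with $b$ distinct values below $s$ and $b'$ distinct values above $s$ is realized by exactly
\[
\binom{s-1}{b}\binom{R-s}{b'}
\]
placements. This is a polynomial in $s$ of degree $b+b'\le m\le L$. So every matrix entry of $\Phi(s)$ is a polynomial of degree at most $L$, and $\sum_s\Delta(s,s')\Phi(s)=0$.
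\end{proof}

\subsection{Bounding the Remaining Diagrams}

Assign to each type $\gamma$ the weight
\[
\omega_\gamma=\begin{cases}|\zeta|\,\|h_i\|&\text{for a site type},\\ |\zeta|\,|J_{ia,jb}|&\text{for a plain bond},\\ 27L|\zeta|\,|J_{ia,jb}|&\text{for a marked bond}.\end{cases}
\]
If $G$ contains $n_\gamma$ copies of $\gamma$, put $\omega(G)=\prod_\gamma\omega_\gamma^{n_\gamma}/n_\gamma!$. Summing absolute values over all slices, and using $|\lambda_v-1|\le3$ and Lemma \ref{lem:leverage}, gives
\begin{equation}\label{eq:Wbound}
\|W(G)\|\le\omega(G).
\end{equation}
Let $\theta=28L|\zeta|g$, so that $\theta\le1/15\le1/(2\e^2)$. The types touching any one site have total weight at most $\theta$. The bond types on a pair $\{i,j\}$ have total weight at most $(\theta/g)w_{ij}$.

The next estimate is of the kind standard in cluster expansions \cite{KP86}.

\begin{lemma}[Attached diagrams]\label{lem:count}
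For every $Y\subseteq[n]$,
\[
\sum_G\omega(G)\,2^{|G|}\,\e^{|Y\cup\supp G|}\le\e^{2|Y|},
\]
where $G$ ranges over the diagrams, including the empty one, in which every connected component meets $Y$.
\end{lemma}
\begin{proof}
We prove the bound for diagrams inside any set $V\supseteq Y$ of sites, by induction on $|V|$. If $Y$ is empty, only the empty diagram occurs and the sum is $1$. Otherwise choose $i\in Y$. Split $G$ into the multiset $G_i$ of elements touching $i$ and a remainder $G'$ inside $V\setminus\{i\}$.

Every component of $G'$ meets the set $Y'=(Y\cup\supp G_i)\setminus\{i\}$, and $|Y'|\le|Y|-1+|G_i|$. Also $|Y\cup\supp G|=1+|Y'\cup\supp G'|$. By induction the sum is at most
\[
\e\sum_{G_i}\omega(G_i)\,2^{|G_i|}\,\e^{2(|Y|-1+|G_i|)}\le\e^{2|Y|-1}\exp(2\e^2\theta)\le\e^{2|Y|}.\qedhere
\]
\end{proof}

The following lemma is the only place where the error analysis uses the cut rank.

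\begin{lemma}[Cycles across a cut]\label{lem:cycle}
For all $c\in[n-1]$ and $\ell\ge1$,
\[
\sum_{i\le c<j}w_{ij}\,(w^\ell)_{ij}\le\ell\,q^2K\,g^{\ell+1}.
\]
\end{lemma}
\begin{proof}
The matrices $J$ and $w$ are symmetric with absolute row sums at most $g$, so both have operator norm at most $g$. Let $P$ project onto the coordinates $i\le c$, and let $P^\perp=I-P$. By Cauchy--Schwarz and the rank bound,
\[
\|PwP^\perp\|_F^2\le q^2\|(J_{ia,jb})_{i\le c<j}\|_F^2\le q^2Kg^2.
\]
Splitting a walk at its first crossing of the cut gives
\[
Pw^\ell P^\perp=\sum_{k=0}^{\ell-1}(PwP)^k\,(PwP^\perp)\,w^{\ell-1-k}P^\perp.
\]
Hence $\|Pw^\ell P^\perp\|_F\le\ell g^{\ell-1}\|PwP^\perp\|_F$. The sum in the statement is at most $\|PwP^\perp\|_F\|Pw^\ell P^\perp\|_F$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:growth}]
Call a diagram \emph{active} if it is connected and contains a marked edge. In any configuration, the components containing a marked edge form active diagrams $G_1,\dots,G_m$ with disjoint supports, where $m\ge0$. Let $X$ be the union of these supports. The remaining events form an arbitrary unmarked configuration on $[n]\setminus X$. Therefore
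\[
U(\lambda)=\sum_{\{G_1,\dots,G_m\}}W(G_1)\cdots W(G_m)\,S_{[n]\setminus X}^R.
\]
Apply Lemma \ref{lem:slice}, and then drop the condition that the supports are disjoint. This gives
\begin{equation}\label{eq:Sigma}
\|U(\lambda)\|_p\le2\,\e^{\Sigma}\,\|\e^{\zeta H}\|_p,\qquad\Sigma=\sum_{G\text{ active}}\|W(G)\|\,\e^{|\supp G|}.
\end{equation}
By Lemma \ref{lem:bridge}, an active diagram contributes to $\Sigma$ only if $|G|\ge L+2$ or some marked edge lies on a cycle. We bound both contributions using \eqref{eq:Wbound}.

\head{Large diagrams.} Apply Lemma \ref{lem:count} with $Y=\{i\}$ and sum over $i$. The connected diagrams with $|G|\ge L+2$ contribute at most $n\e^22^{-L-2}\le1$.

\head{Diagrams with a marked edge on a cycle.} Such a diagram contains a marked edge on a pair $i<j$ belonging to some $v\in\cA$. It also contains a path of $\ell\ge1$ other edges from $i$ to $j$, through a set $Y$ of $\ell+1$ distinct sites. Remove these $\ell+1$ edges to obtain $G'$. Every component of $G'$ meets $Y$, and $\supp G=Y\cup\supp G'$. Moreover, $\omega(G)$ is at most $\omega(G')$ times the product of the weights of the removed edges.

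By Lemma \ref{lem:count}, the sum over $G'$ is at most $\e^{2(\ell+1)}$. For fixed $i,j,\ell$, the sum over the removed edges is at most $(\theta/g)^{\ell+1}w_{ij}(w^\ell)_{ij}$. All pairs belonging to $v$ cross the cut between $I_v^-$ and $I_v^+$. So Lemma \ref{lem:cycle} bounds the contribution of $v$ by
\[
q^2K\sum_{\ell\ge1}\ell\,(\e^2\theta)^{\ell+1}\le q^2K\sum_{\ell\ge1}\ell\,2^{-\ell-1}=q^2K.
\]
Thus $\Sigma\le1+q^2K|\cA|$, and \eqref{eq:Sigma} completes the proof.
\end{proof}

\subsection{Truncating the High Modes}

\begin{lemma}\label{lem:error}
The operator $M$ in \eqref{eq:M} satisfies $M\approx_\delta\e^{\zeta H}$.
\end{lemma}
\begin{proof}
For a polynomial $F$ in $\lambda_v$, let $\mathcal E_vF$ be its value at $\lambda_v=1$. Let $\mathcal R_vF$ be the sum of its coefficients of degree greater than $Q$. Cauchy's formula gives
\[
\mathcal R_vF=\frac1{2\pi i}\oint_{|\lambda_v|=2}\frac{F(\lambda_v)}{\lambda_v^{Q+1}(\lambda_v-1)}\,d\lambda_v,
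\]
which has norm at most $2^{-Q}$ times the maximum norm of $F$ on that circle. By definition,
\[
M=\prod_v(\mathcal E_v-\mathcal R_v)\,U=\sum_{\cA}(-1)^{|\cA|}\prod_{v\in\cA}\mathcal R_v\prod_{v\notin\cA}\mathcal E_v\;U.
\]
The summand for $\cA=\emptyset$ is $S^R$. We bound the others by Lemma \ref{lem:growth}. Since $2^{-Q}\e^{q^2K}\le2^{-L}\le\delta/(24n)$,
\[
\frac{\|M-S^R\|_p}{\|\e^{\zeta H}\|_p}\le2\e\sum_{\cA\ne\emptyset}2^{-L|\cA|}\le2\e\big((1+2^{-L})^n-1\big)\le4\e\,n2^{-L}\le\frac\delta2.
\]
Lemma \ref{lem:slice} accounts for the remaining $\delta/2$.
\end{proof}

\subsection{Bounding the Bond Dimension}\label{sec:bond}

The couplings belonging to a vertex $v$ form a submatrix of a cut matrix, so they have rank at most $K$. Hence there are one-site operators $A_{v,k,i}$ and $B_{v,k,j}$ such that
\begin{equation}\label{eq:factor}
\sum_{a,b}J_{ia,jb}\,O_{i,a}\otimes O_{j,b}=\sum_{k=1}^KA_{v,k,i}\otimes B_{v,k,j}\qquad(i\in I_v^-,\ j\in I_v^+).
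\end{equation}
Likewise, using $L+1$ \emph{low} modes and $R$ \emph{high} modes, we can factor
\begin{equation}\label{eq:modes}
\Pi(s,s')=\sum_{\mu\text{ low}}u_\mu(s)u'_\mu(s'),\qquad\Delta(s,s')=\sum_{\mu\text{ high}}u_\mu(s)u'_\mu(s').
\end{equation}

For each \emph{label} $\nu=(v,k,\mu)$, introduce commuting variables $x_\nu$ and $y_\nu$. To site $i$ we attach the operator-valued polynomial
\begin{multline}\label{eq:site}
F_i=\prod_{s=1}^R\Big(I+\tau h_i+\sum_{v:\,i\in I_v^-}\sum_{k,\mu}\tau\,u_\mu(s)\,x_{v,k,\mu}\,A_{v,k,i}\\
+\sum_{v:\,i\in I_v^+}\sum_{k,\mu}u'_\mu(s)\,y_{v,k,\mu}\,B_{v,k,i}\Big),
\end{multline}
with the factors ordered by increasing $s$. For a multi-index $m=(m_\nu)$, let $\mathrm{hi}_v(m)$ be the sum of the $m_\nu$ over the high labels of $v$. Define a linear functional on polynomials by
\[
\cW_\lambda(x^my^{m'})=\mathbf 1[m=m']\prod_\nu m_\nu!\prod_v\lambda_v^{\mathrm{hi}_v(m)}.
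\]

\begin{lemma}\label{lem:wick}
$U(\lambda)=\cW_\lambda(F_1\otimes\cdots\otimes F_n)$.
\end{lemma}
\begin{proof}
Expanding the product selects one summand of \eqref{eq:site} for each slot. The factor $\mathbf 1[m=m']\prod_\nu m_\nu!$ counts the ways of matching, for every $\nu$, the slots that selected $x_\nu$ with those that selected $y_\nu$. Exchange the order of summation, so that the matching of slots is chosen first and the labels afterwards.

Consider a matched pair of slots $(i,s)$ and $(j,s')$. Its vertex $v$ is determined by $i$ and $j$. By \eqref{eq:modes}, the sum over $\mu$ gives $\tau\kappa_v(s,s')$. By \eqref{eq:factor} and bilinearity, the sum over $k$ gives the sum over $a,b$ of $J_{ia,jb}$ with $O_{i,a}$ and $O_{j,b}$ placed in the two slots. These are exactly the bond events of Definition \ref{def:config}.
\end{proof}

Call a monomial $x^my^{m'}$ \emph{admissible} if $\mathrm{hi}_v(m)\le Q$ and $\mathrm{hi}_v(m')\le Q$ for every $v$. By Lemma \ref{lem:wick}, $M$ is obtained from $F_1\otimes\cdots\otimes F_n$ by deleting the inadmissible monomials and applying $\cW_\lambda$ at $\lambda=(1,\dots,1)$. Multiples of inadmissible monomials are inadmissible, so the deletion may be performed after every multiplication.

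\begin{proof}[Proof of Proposition \ref{prop:step}]
By Lemma \ref{lem:error}, only the bond dimension remains to be bounded. Multiply $F_1,F_2,\dots$ from left to right. The variables of a vertex $v$ occur only at the sites of $I_v$, and $\cW_\lambda$ factors over vertices. So we may apply $\cW_\lambda$ to the variables of $v$ as soon as the last site of $I_v$ has been processed. After site $c$, the remaining variables belong to the vertices with $c,c+1\in I_v$. We use the admissible monomials in these variables as the bond index.

There are at most $\lceil\log n\rceil$ such vertices. For each of them, the $x$ variables consist of $K(L+1)$ low ones, each of degree at most $nR$, and $KR$ high ones, of total degree at most $Q$. The same holds for the $y$ variables. The bond dimension is therefore at most
\begin{equation}\label{eq:chi0}
\chi_0=\Big((nR+1)^{K(L+1)}(KR+1)^Q\Big)^{2\lceil\log n\rceil}.
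\end{equation}
Since $\log(nR)$ and $\log(KR)$ are $O(L)$, and $Q=O(K+L)$, we have $\log\chi_0=O(KL^3)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rank}, except for the running time]
Let $N=\lceil C\Lambda\log(n\Lambda/\epsilon)\rceil$, $\zeta=z/N$ and $\delta=\epsilon/(2N)$. Then $L=O(\log(n\Lambda/\epsilon)+\log C)$. For a sufficiently large constant $C$ we have $|\zeta|g\le1/(420L)$, so Proposition \ref{prop:step} applies and gives an MPO $M$. By Lemma \ref{lem:holder}(a), $M^N$ approximates $\e^{zH}$ with relative error at most $\e^{\epsilon/2}-1\le\epsilon$. Its bond dimension is at most $\chi_0^N=\exp(O(K\Lambda\log^4(n\Lambda/\epsilon)))$.
\end{proof}

\section{Hardness without Hankel Structure.}\label{sec:hard}

We use the following form of the hardness of approximating \textsc{Max-Cut} \cite{Has01}. There is a constant $\eta\in(0,1)$ such that it is NP-hard to estimate the maximum cut of a graph with edge set $E$ within additive error $\eta|E|$. By increasing $\alpha$ slightly, we may assume that it is rational.

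Our gadget is Dyson's hierarchical model \cite{Dys69}, and the next lemma is a version of his argument for long-range order. A \emph{block of height $h$} has $2^h$ consecutive Ising spins. Two spins whose smallest common dyadic interval has length $2^r$ are coupled by $J_{ij}=-2^{-\lceil\alpha r\rceil}$, so that $|J_{ij}|\le|i-j|^{-\alpha}$. Let $\mathbb P_h$ be the Gibbs distribution of the block, and let $\bar\sigma\in[-1,1]$ be its average spin.

\begin{lemma}\label{lem:dyson}
There is a $\beta_0\ge1$, depending only on $\alpha$ and $\eta$, such that the following holds for all $\beta\ge\beta_0$ and all $h$. Some $x_h\in[0,1]$ satisfies $x_h^2\ge1-\eta$ and
\[
\mathbb P_h(\bar\sigma=x_h)=\mathbb P_h(\bar\sigma=-x_h)\ge2^{-h-2}.
\]
\end{lemma}
\begin{proof}
The distribution $\mathbb P_r$ is $\mathbb P_{r-1}\otimes\mathbb P_{r-1}$ reweighted by $\exp(\beta b_r\bar\sigma_1\bar\sigma_2)$. Here $\bar\sigma_1,\bar\sigma_2$ are the averages of the two halves, and $b_r=2^{2r-2-\lceil\alpha r\rceil}\ge2^{(2-\alpha)r-3}$. Put $\delta_r=(2r+3)/(\beta b_r)$. Starting from $x_0=1$, we find $x_r$ with the stated probability and with $x_r^2\ge x_{r-1}^2-\delta_r$.

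Before normalization, the event $\bar\sigma_1=\bar\sigma_2=x_{r-1}$ has mass at least $4^{-r-1}\exp(\beta b_rx_{r-1}^2)$. Since $\bar\sigma_1\bar\sigma_2\le\bar\sigma^2$, the event $\bar\sigma^2<x_{r-1}^2-\delta_r$ has mass at most $\e^{-2r-3}\exp(\beta b_rx_{r-1}^2)$, which is smaller. Hence $\mathbb P_r(\bar\sigma^2\ge x_{r-1}^2-\delta_r)\ge1/2$. The average takes at most $2^{r+1}$ values, so one value in this event has probability at least $2^{-r-2}$. Let $x_r$ be its absolute value, and use the spin-flip symmetry.

Since $\alpha<2$, the series $\sum_r(2r+3)/b_r$ converges. Thus $\sum_r\delta_r\le\eta$ for large $\beta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hard}]
Take a graph on $[m]$ with $E\ne\emptyset$. Place $m$ blocks of height $h$ side by side, so that $n=m2^h$. Let $\gamma$ be the largest power of two that is at most $n^{-\alpha}$. For each edge $uv\in E$, couple every spin of block $u$ to every spin of block $v$ by $J_{ij}=\gamma$. All couplings satisfy $|J_{ij}|\le|i-j|^{-\alpha}$.

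Let $Z$ be the partition function, and let $Z_0$ be the partition function without the couplings between blocks. With $\Gamma=\beta\gamma4^h\ge2^{(2-\alpha)h}/(2m^\alpha)$,
\[
Z/Z_0=\mathbb E\exp\Big(-\Gamma\sum_{uv\in E}\bar\sigma_u\bar\sigma_v\Big),
\]
where the blocks are independent with law $\mathbb P_h$. By multilinearity, the maximum of $-\sum_{uv}\bar\sigma_u\bar\sigma_v$ over $[-1,1]^m$ is $\mathrm{OPT}=2\,\mathrm{maxcut}-|E|$, which lies in $[0,|E|]$. For a lower bound on $Z/Z_0$, set each $\bar\sigma_u=\pm x_h$ according to a maximum cut. Lemma \ref{lem:dyson} then gives
\[
\Gamma(\mathrm{OPT}-\eta|E|)-(h+2)m\le\ln(Z/Z_0)\le\Gamma\cdot\mathrm{OPT}.
\]
Choose $h=O(\log m)$ so that $(h+2)m+2\le\eta\Gamma$. Then $n=\poly(m)$. Approximations of $Z$ and $Z_0$ within a factor of $2$ determine $\ln(Z/Z_0)$ within $2$. They therefore determine $\mathrm{OPT}$ within $2\eta|E|$, and the maximum cut within $\eta|E|$.
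\end{proof}

\section{Quasi-Polynomial Time Algorithm for Power-Law Chains.}\label{sec:alg}

\subsection{Sparsifying the Couplings}

The following is the bucket sparsification of \cite{KMS25}, in the entrywise form that we need. We do not need to bound the new weights, so arbitrary nodes can take the place of Chebyshev nodes.

\begin{lemma}[Bucket sparsification]\label{lem:bucket}
Let $f$ be completely monotone and let $\eta\in(0,1)$. From $f(1),\dots,f(n-1)$, one can compute in time $\poly(n,\log(1/\eta))$ a function $\wt f$ such that:
\begin{enumerate}
\item $|f(r)-\wt f(r)|\le\eta f(1)$ for all $r\in[n-1]$;
\item for every $c$, the matrix $(\wt f(j-i))_{i\le c<j}$ has rank $O(\log n\log(n/\eta))$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $m=\lceil\log n\rceil$ and $\ell=\lceil\log(\e\sqrt n/\eta)\rceil$. Partition $[0,1]$ into the buckets
\[
[1-2^{1-k},\,1-2^{-k})\quad(k\in[m])\qquad\text{and}\qquad[1-2^{-m},\,1].
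\]
Cut each bucket into two halves, and choose $\ell$ distinct rational nodes in each half. Let $T$ be the set of all $2(m+1)\ell$ nodes.

Consider a bucket of length $\rho$. The discs of radius $\rho$ around its points lie in $\{|x|\le1+1/n\}$, where $|x^{r-1}|\le\e$ for all $r\le n$. By Lemma \ref{lem:interp}, interpolation in the half containing $x$ gives
\[
\Big|x^{r-1}-\sum_{u\in T}c_u(x)\,u^{r-1}\Big|\le\e\,2^{-\ell}.
\]
The coefficients $c_u(x)$ are Lagrange basis polynomials or zero, and they do not depend on $r$. Integrate against the measure in \eqref{eq:cm}, whose mass is $f(1)$. This shows that some combination of the sequences $(u^{r-1})_r$, for $u\in T$, is within $\e2^{-\ell}f(1)$ of $f$ in every entry.

Let $\wt f(r)=\sum_{u\in T}c_uu^{r-1}$ be the least squares fit to $f$ on $[n-1]$. Its Euclidean error is at most $\sqrt n\,\e2^{-\ell}f(1)\le\eta f(1)$, which proves the first claim. For the second, write $\wt f(j-i)=\sum_uc_u\,u^{c-i}\,u^{j-c-1}$. This has rank at most $|T|$.
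\end{proof}

\subsection{Computing the Tensors}

\begin{center}
\fbox{\begin{minipage}{0.94\textwidth}
\textbf{Algorithm 1.} \textsc{PowerLawExponential}$(H,z,\epsilon)$
\begin{enumerate}
\item Apply Lemma \ref{lem:bucket} to each $f_a$ with $\eta=\epsilon/(8n^2\Lambda)$. Call the resulting Hamiltonian $\wt H$.
\item Choose $N,\zeta,\delta,L,R,Q$ as in Section \ref{sec:exist}, for the Hamiltonian $\wt H$ and error $\epsilon/2$.
\item Compute the factorizations \eqref{eq:factor} and \eqref{eq:modes}.
\item For each site $i$, expand $F_i$ in \eqref{eq:site}, deleting inadmissible monomials after each multiplication.
\item Assemble the tensors of $M$ as in the proof of Proposition \ref{prop:step}, and return $M^N$.
\end{enumerate}
\end{minipage}}
\end{center}

\begin{proof}[Proof of the running time in Theorem \ref{thm:rank}]
Run steps 2 to 5 on the given Hamiltonian. Step 3 is Gaussian elimination on matrices of size $\poly(n,R)$. The variables of $F_i$ belong to the at most $\lceil\log n\rceil$ vertices whose intervals contain $i$. So the count \eqref{eq:chi0} also bounds the number of monomials in step 4, and the $R$ multiplications take time $\poly(R,\chi_0)$.

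To form the tensor at site $i$, multiply each incoming bond monomial by each monomial of $F_i$. Discard the product if it is inadmissible, and otherwise apply $\cW_\lambda$, at $\lambda=(1,\dots,1)$, to the vertices whose intervals end at $i$. The remaining monomial is the outgoing bond index. This takes time $\poly(\chi_0)$. Finally, the tensors of $M^N$ take time $\poly(n,\chi_0^N)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We put $\wt H$ in the form of Definition \ref{def:ham}, with $q=2B+d^2$. At site $i$ we use the operators $A_{a,i}$ and $A'_{a,i}$, together with a fixed Hermitian basis in which to expand the nearest-neighbor terms. Those terms add at most $d^2$ to the cut rank and $O(1)$ to the strength. By Lemma \ref{lem:bucket}, $\wt H$ has strength $O(g)$ and cut rank $K=O(\log n\log(n\Lambda/\epsilon))$.

Since $\sum_af_a(1)\le g$, we have $|z|\,\|H-\wt H\|\le|z|n^2\eta g\le\epsilon/8$. Lemma \ref{lem:holder}(b) gives $\e^{z\wt H}\approx_{\epsilon/4}\e^{zH}$. By Theorem \ref{thm:rank}, the output approximates $\e^{z\wt H}$ with relative error $\epsilon/2$. The total relative error is at most
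\[
\frac\epsilon4+\frac\epsilon2\Big(1+\frac\epsilon4\Big)\le\epsilon.
\]
The running time is $\exp(O(K\Lambda\log^4(n\Lambda/\epsilon)))=\exp(O(\Lambda\log^6(n\Lambda/\epsilon)))$.
\end{proof}

\section{Applications.}\label{sec:apps}

\head{Thermal states.} Let $\rho=\e^{-\beta H}/\tr\e^{-\beta H}$. Theorem \ref{thm:main} with $z=-\beta$ and $p=1$ shows that $\tr M$ approximates the partition function with relative error $\epsilon$.

Now take $z=-\beta/2$ and $p=2$, and view $M$ as a vector in the doubled Hilbert space. After normalization, it is a matrix product state within distance $2\epsilon$ of a purification of $\rho$. Hence $\wt\rho=MM^\dagger/\tr(MM^\dagger)$ satisfies $\|\wt\rho-\rho\|_1\le4\epsilon$. Expectations of product operators in $\wt\rho$ are tensor contractions. So we can compute correlation functions, and we can sample the outcomes of measuring all sites by conditioning on one site at a time. The cost is polynomial in $n$ and the bond dimension.

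\head{Real-time dynamics.} With $z=-it$ and $p=\infty$, we get $\|M-\e^{-itH}\|\le\epsilon$. Applying $M$ to a product state gives a matrix product state from which we can sample in the same way. Thus a quench of \eqref{eq:model} with $|t|g\le\polylog(n)$ can be sampled classically in quasi-polynomial time, with inverse polynomial error in total variation.

\head{Mutual information.} The general bound of \cite{WVHC08} on the thermal mutual information across a cut is $O(\beta n^{2-\alpha})$ for $1<\alpha<2$. Take $\epsilon=1/n$ above. The purification of $\wt\rho$ has Schmidt rank at most its bond dimension $\chi$, so the mutual information of $\wt\rho$ is at most $2\log\chi$. By Fannes' inequality, passing to $\rho$ changes each entropy by $O(1)$. The mutual information of $\rho$ is therefore $O(\Lambda\log^6(n\Lambda))$, with $\Lambda=1+\beta g$. This needs no assumption on correlations and holds at phase transitions.

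\head{Higher dimensions.} Consider the analog of \eqref{eq:model} on the grid $[m]^D$, where $D$ is constant and $n=m^D$. Let the long-range couplings be $|x-y|^{-\alpha}$ with $\alpha\ge0$, possibly multiplied by a normalizing factor at most $1$. Let $g$ be the strength. We claim that the guarantee of Theorem \ref{thm:main} can be achieved in time
\[
\exp\big(\Lambda\,n^{1-1/D}\polylog(n\Lambda/\epsilon)\big).
\]

Order the sites lexicographically, and fix a vertex $v$ of the binary tree. Suppose the last site of $I_v^-$ lies in the layer $x_1=c$. Among the couplings belonging to $v$, keep those that touch this layer, which have rank $O(m^{D-1})$. The others have $x_1<c<y_1$. Bucket their rows according to $c-x_1\in[2^k,2^{k+1})$, and halve each bucket.

If $\varrho$ is the transverse distance between $x$ and $y$, the function $\xi\mapsto((y_1-\xi)^2+\varrho^2)^{-\alpha/2}$ is analytic and bounded by $1$ on $\operatorname{Re}\xi\le c$. By Lemma \ref{lem:interp}, interpolating in $x_1$ at $\ell$ nodes per half-bucket has error $2^{-\ell}$. It leaves rank $O(\ell\,m^{D-1}\log m)$. Do this at every vertex, with $\ell=O(\log(n\Lambda/\epsilon))$. A cut is crossed only by pairs belonging to at most $\lceil\log n\rceil$ vertices, so the new Hamiltonian has cut rank $m^{D-1}\polylog(n\Lambda/\epsilon)$. The claim follows from Theorem \ref{thm:rank} and Lemma \ref{lem:holder}(b).

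\section{Conclusion.}\label{sec:conclusion}

We close with three questions that our methods do not resolve.
\begin{enumerate}
\item Is there a polynomial time algorithm for exact power laws with $1<\alpha<2$ at constant temperature? Or is quasi-polynomial time necessary under the exponential time hypothesis? The reduction in Theorem \ref{thm:hard} uses couplings of large cut rank and does not decide this.
\item Does Theorem \ref{thm:rank} extend to terms acting on three or more distant sites? Lemma \ref{lem:cycle} uses the fact that the couplings form a matrix.
\item For short-range chains, the logarithm of the bond dimension of a Gibbs state grows sublinearly in $\beta$ \cite{KAA21}. Can the factor $\Lambda$ in Theorem \ref{thm:rank} be improved in the same way for real $z$?
\end{enumerate}

\end{document}
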